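\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Leb}{Leb}

\title[Stark localization in two dimensions]{Localization by an electric field in two dimensions and Floquet's theorem with two frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Multi-scale analysis, Stark localization, reducibility, quasi-periodic driving, subharmonic functions.}

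\begin{document}

\begin{abstract}
Let $A$ be a stationary self-adjoint matrix on $\Z^2$ with exponentially decaying entries. We prove that, for almost every electric field $F$, the operator $A+F\cdot n$ almost surely has pure point spectrum with exponentially decaying eigenfunctions. The field may be arbitrarily weak, and $A$ need not be random. The proof combines a deterministic inductive estimate for Green's functions with a determinant bound obtained at complex fields. This bound also excludes ballistic motion in every dimension. As applications, we obtain localization for the Harper model in an electric field at every magnetic flux, and we show that every analytic finite-dimensional quantum system driven by two frequencies is reducible for almost all frequencies, whatever the amplitude of the drive.
\end{abstract}

\maketitle

\section{Introduction}

A particle on $\Z$ in a uniform electric field is localized for an elementary reason. The potential $Fn$ has compact resolvent, so no bounded perturbation can create continuous spectrum. This is the Wannier--Stark ladder \cite{Wan}; see \cite{DHLV} for a recent extension to interacting particles.

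In dimension $d\ge2$ the situation changes. For an irrational direction the values $F\cdot n$ are dense, and conservation of energy only confines the particle to a neighborhood of a hyperplane. A scalar translation invariant hopping can still be treated explicitly \cite{GM}. With several bands, a magnetic field or a non-constant deterministic potential, one meets a small divisor problem, and at weak fields it has no small parameter.

The same operators govern quasi-periodically driven systems. The quasi-energy operator of $i\dot u=h(\theta+\omega t)u$ is a Stark operator with field $\omega$, and its localization amounts to a Floquet representation of the solutions \cite{BJL}. For $h$ close to a constant, KAM theory gives such a representation for typical parameters \cite{BJL,Kri99}, though not for all of them \cite{Eli}. Far from constants, with two frequencies, renormalization shows that reducible systems are dense \cite{Kri01,Kar}. In those theorems the frequency is fixed and the system is perturbed, so they do not decide what happens to a given $h$.

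There is also a real obstruction, namely the systems of non-zero degree \cite{Fra}. It has a simple physical meaning. In a weak field, a band with non-zero Chern number carries a Hall current along the equipotential lines. For driven systems this is topological frequency conversion \cite{MRH}. Numerical and heuristic studies indicate that tunneling between bands eventually stops the motion unless the parameters are finely tuned \cite{KCM,CMC}. We know of no proof of this, even for the Harper model or for a two-level system.

The goal of this paper is to prove it for every stationary medium in two dimensions. The medium may be periodic, quasi-periodic or random, and it may carry magnetic fields and internal degrees of freedom. The closest results known to us that hold without a small parameter concern particular one-dimensional models: electric quantum walks \cite{CW} and a model derived from the kicked rotor \cite{SW}.

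Our inductive estimate adapts a counting idea from Liu \cite{Liu}, which develops \cite{BGS}. There, the multi-scale step is split into two statements that involve no dynamics. The first is deterministic: a count of bad boxes and a subexponential bound on norms give off-diagonal decay on a larger scale. The second is Cartan's estimate: a bound at one point controls, in measure, the determinant of an analytic family of non-self-adjoint matrices. Theorems \ref{thmmsa} and \ref{thmdet} resemble these two statements. They are not special cases of the results in \cite{Liu}, and we prove them in full.

Two ingredients are different. Firstly, the analytic parameter is the field itself, and the point at which the determinant can be computed is at imaginary infinity. The resulting inequality is in the spirit of Herman's subharmonicity argument \cite{Her} and of the trace formulas of \cite{ZF}. It says that the return amplitude of a filled half-space decays at most exponentially in time, on average over the field. Ballistic motion would make it decay faster. Secondly, discrepancy estimates are unavailable for a general stationary medium. We count resonances instead by comparing the spectra of neighboring slabs, which gives a bound that is uniform in the energy and can be handled by the ergodic theorem.

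Several other ideas are borrowed. The asymptotic velocity is used as in \cite{AK}. That slow transport can start a multi-scale analysis is a theme of \cite{GK}. The weak $L^1$ bound comes from \cite{AENSS}, and the final two-box argument follows \cite{vDK}.

\section{Main results}

Let $A$ be a self-adjoint operator on $\ell^2(\Z^d;\C^q)$ whose $q\times q$ entries satisfy
\begin{equation}\label{decay}
\|A(n,n')\|\le Ke^{-c_1|n-n'|},\qquad K,c_1>0,
\end{equation}
where $|n|=\max_i|n_i|$. Let $X_i$ be multiplication by $n_i$, and write $X=X_1$. Denote by $P_n$ the projection onto the site $n$ and by $\|\cdot\|_2$ the Hilbert--Schmidt norm. We study
\[
H=A+F_1X_1+\dots+F_dX_d,\qquad F\in\R^d .
\]

For the first theorem, let $d=2$ and $F=(s,1)$. Given an interval $I\subset\Z$, let $R_I$ be the projection onto the slab $\{n:n_1\in I\}$. Put $H_I=R_IHR_I$ and $G_I(E)=(H_I-E)^{-1}$. Both act on the slab, and $G_I$ is extended by zero. When $I$ is finite, $H_I$ has compact resolvent. With $\kappa=c_1/2$ and $w_a=e^{-\kappa|X-a|}$, define
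\[
g_{[a,b)}(E)=\max\big\{\|w_bG_{[a,b)}(E)w_a\|,\ e^{-\kappa(b-a)}\big\}.
\]
This measures the transmission through the slab. We set it equal to $\infty$ on the spectrum.

Fix an integer $N\ge1$ and put $N_j=2^jN$. Let $\D_j$, $j\ge0$, consist of the intervals $[kN_j,(k+1)N_j)$, $k\in\Z$. We call these intervals dyadic. For dyadic $J$, let $\Sigma_J$ be the union of $\spec H_I$ over all dyadic $I\subset J$, and let
\[
m_J(E)=\log_+\frac1{\dist(E,\Sigma_J)} .
\]
If $J\in\D_j$, $j\ge1$, has halves $J'$ and $J''$, let
\[
\Phi_J(E_0)=\log_+\frac{2}{\dist(\Sigma_{J'}\cap W,\ \Sigma_{J''}\cap W)},\qquad W=[E_0-2,E_0+2].
\]
The distance to an empty set is infinite.

\begin{theorem}\label{thmmsa}
Assume \eqref{decay}. There are $i_0=i_0(K,c_1)$ and $j_0=j_0(N)$ with the following property. Let $i\ge i_0$, $j\ge\max\{i,j_0\}$, $J\in\D_j$ and $|E-E_0|\le1$. Suppose that
\begin{enumerate}
\item[(a)] at least one third of the intervals $I\in\D_i$ contained in $J$ satisfy $g_I(E)\le e^{-2^i}$;
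\item[(b)] $\sum_{I\in\D_l,\,I\subset J}\Phi_I(E_0)\le2^{j-l/2}$ for $i<l\le j$;
\item[(c)] $m_J(E)\le N_j^{1/2}$.
\end{enumerate}
Then $g_J(E)\le e^{-2^j/4}$.
\end{theorem}

\begin{remark}
Conditions (a) and (b) replace the sublinear bound of \cite{Liu}, and (c) is the subexponential bound on norms. Condition (b) does not involve $E$. It is what allows the small scale $N_i$ to stay fixed while $j\to\infty$.
\end{remark}

\begin{theorem}\label{thmdet}
Let $B$ and $X$ be Hermitian matrices of the same finite size, and suppose that $X$ has integer eigenvalues. Let $\Pi=1_{[0,\infty)}(X)$ and $\Pi^\perp=1-\Pi$. Then for every $t>0$,
\[
\int_\R-\log\big|\det\big(\Pi e^{-it(B+sX)}\Pi\big)\big|\,ds\le\pi t\,\|\Pi^\perp B\Pi\|_2^2 ,
\]
where the determinant is taken on the range of $\Pi$.
\end{theorem}

Now let $T$ be a measure preserving action of $\Z^d$ on a standard probability space $(\Omega,\PP)$. A measurable family $A(x)$, $x\in\Omega$, is called \emph{stationary} if
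\begin{equation}\label{stat}
A(x;n+k,n'+k)=A(T^kx;n,n')\qquad(n,n',k\in\Z^d).
\end{equation}
We require \eqref{decay} uniformly in $x$. The space $\Omega$ may be a single point.

\begin{theorem}\label{thmbal}
Let $d\ge1$, and assume \eqref{decay} and \eqref{stat}. For every $F_2,\dots,F_d$ and almost every $F_1$,
\begin{equation}\label{subbal}
\lim_{t\to\infty}t^{-2}\,\E\|X_1e^{-itH}P_0\|_2^2=0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{thmloc}
Let $d=2$, and assume \eqref{decay} and \eqref{stat}. For every $F_2\ne0$ and almost every $F_1$, the following hold almost surely.
\begin{enumerate}
\item $H$ has pure point spectrum, and all its eigenfunctions decay exponentially.
\item For every bounded interval $\Delta$, every $p>0$ and every finitely supported $\phi$,
\[
\sup_{t\in\R}\big\||n|^pe^{-itH}1_\Delta(H)\phi\big\|<\infty .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
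\begin{enumerate}
\item The exceptional set of fields depends on $A$, and a Diophantine condition cannot replace it. See the non-reducible systems in \cite{Eli,CMC}.
\item The proof gives no explicit bound on the localization length. For $d\ge3$ we prove only Theorem \ref{thmbal}.
\end{enumerate}
\end{remark}

Section \ref{sapp} contains the applications. Theorem \ref{thmmsa} is proved in Section \ref{smsa} and Theorem \ref{thmbal} in Section \ref{sbal}. In Sections \ref{sinit} and \ref{sres} we verify conditions (a) and (b), and in Section \ref{sloc} we deduce Theorem \ref{thmloc}. The applications are proved in Section \ref{sproofapp}, and Theorem \ref{thmdet} in the Appendix.

\section{Applications}\label{sapp}

We say that an operator is \emph{localized} if it has pure point spectrum with exponentially decaying eigenfunctions.

\subsection{The Harper model in an electric field}
For $\alpha,\lambda\in\R$, let
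\begin{align*}
(H\psi)(n)={}&\psi(n+e_1)+\psi(n-e_1)+(F\cdot n)\psi(n)\\
&+\lambda e^{2\pi i\alpha n_1}\psi(n-e_2)+\lambda e^{-2\pi i\alpha n_1}\psi(n+e_2).
\end{align*}

\begin{corollary}\label{corharper}
For every $\alpha$, $\lambda$ and $F_2\ne0$, this operator is localized for almost every $F_1$.
\end{corollary}

Theorem \ref{thmloc} also applies directly to every periodic tight-binding model on $\Z^2$, whatever the Chern numbers of its bands.

\subsection{Driven systems: two frequencies}
Let $\T=\R/2\pi\Z$, and let $h$ be a real analytic function on $\T^d$ with values in the Hermitian $q\times q$ matrices. Denote by $\mathcal U(t,\theta)$ the solution of
\[
i\partial_t\,\mathcal U=h(\theta+\omega t)\,\mathcal U,\qquad\mathcal U(0,\theta)=1 .
\]

\begin{theorem}\label{thmfloq}
Let $d=2$. For every $\omega_2\ne0$ and almost every $\omega_1$, there are a real analytic map $Z:\T^2\to U(q)$ and a real diagonal matrix $\mu$ such that
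\[
\mathcal U(t,\theta)=Z(\theta+\omega t)\,e^{-it\mu}\,Z(\theta)^{-1}\qquad\text{for all }t,\theta .
\]
\end{theorem}

No smallness, genericity or topological assumption is made on $h$.

\subsection{Driven systems: arbitrary $d$}
Up to the factor $\omega_1$, the next quantity is the mean power that the first drive delivers to the system.

\begin{corollary}\label{corpump}
For every $\omega_2,\dots,\omega_d$ and almost every $\omega_1$,
\[
\frac1t\int_0^t\mathcal U(\tau,\theta)^*\,\partial_1h(\theta+\omega\tau)\,\mathcal U(\tau,\theta)\,d\tau\longrightarrow0\quad\text{in }L^2(d\theta).
\]
\end{corollary}

\subsection{Driven chains}
Let $B(x,\theta)=\sum_kB_k(x)e^{ik\theta}$ be self-adjoint on $\ell^2(\Z)$. Assume that each $B_k$ is stationary and that $|B_k(x;n,n')|\le Ke^{-c_1(|k|+|n-n'|)}$.

\begin{corollary}\label{corchain}
For every $\omega>0$ and almost every $F\in\R$, the one-period propagator of $i\dot u=(B(x,\omega t)+FX)u$ is almost surely localized.
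\end{corollary}

\section{Multi-scale analysis}\label{smsa}

In this section and in Sections \ref{sinit}--\ref{sloc}, $d=2$ and $F=(s,1)$. Unless stated otherwise, $C$ depends only on $K$, $c_1$ and $q$.

\subsection{Resolvent identities}
If $n_1<a\le n_1'$, then $|n_1-a|+|n_1'-a|=|n_1-n_1'|$. Hence, for $I\subset(-\infty,a)$ and $I'\subset[a,\infty)$, the Schur test gives
\begin{equation}\label{cut}
R_IAR_{I'}=w_a\Gamma w_a\quad\text{with }\|\Gamma\|\le C(K,c_1),
\end{equation}
and the same holds for $R_{I'}AR_I$.

\begin{lemma}\label{lemres}
Let $a<b<c$, and let $E\in\R$ lie outside $\spec H_I$ for $I=[a,b)$, $[b,c)$ and $[a,c)$. Put $Q=1+\sum_I\|w_bG_Iw_b\|$, the sum being over these three intervals. Then
\begin{equation}\label{submult}
g_{[a,c)}\le CQ^3g_{[a,b)}\,g_{[b,c)} .
\end{equation}
If $H\psi=E\psi$ pointwise and $(1+|X|)^{-1}\psi\in\ell^2$, then
\begin{align}
\|R_{[a,c)}\psi\|&\le C\|G_{[a,c)}\|\,(\|w_a\psi\|+\|w_c\psi\|),\label{bulk}\\
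\|w_b\psi\|&\le CQ^2(g_{[a,b)}+g_{[b,c)})(\|w_a\psi\|+\|w_c\psi\|).\label{mid}
\end{align}
Here $C=C(K,c_1)$.
\end{lemma}

\begin{proof}
Write $G=G_{[a,c)}$, $G_0=G_{[a,b)}+G_{[b,c)}$, $g'=g_{[a,b)}$ and $g''=g_{[b,c)}$. By \eqref{cut}, the coupling between the two slabs is $V=w_b\Gamma w_b$ with $\|\Gamma\|\le C$. We have
\begin{equation}\label{resid}
G=G_0-GVG_0=G_0-G_0VG=G_0-G_0(V-VGV)G_0 .
\end{equation}
On $[a,b)$ we have $w_c=e^{-\kappa(c-b)}w_b$, and on $[b,c)$ we have $w_a=e^{-\kappa(b-a)}w_b$. Therefore
\[
\|w_cG_0w_a\|\le2g'g'',\qquad\|w_bG_0w_a\|\le2Qg',\qquad\|w_cG_0w_b\|\le2Qg''.
\]
The last form of \eqref{resid} now gives \eqref{submult}. The first two forms, together with $G=G^*$, give
\begin{equation}\label{half}
\|w_bGw_a\|\le CQ^2g',\qquad\|w_bGw_c\|\le CQ^2g'' .
\end{equation}

By \eqref{cut}, the equation for $\psi$ implies
\[
R_{[a,c)}\psi=-G(w_a\Gamma'w_a+w_c\Gamma''w_c)\psi,\qquad\|\Gamma'\|,\|\Gamma''\|\le C .
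\]
This proves \eqref{bulk}. With \eqref{half}, it also bounds $\|w_bR_{[a,c)}\psi\|$ as required in \eqref{mid}. The remaining part of $w_b\psi$ has norm at most $e^{-\kappa(b-a)}\|w_a\psi\|+e^{-\kappa(c-b)}\|w_c\psi\|$.
\end{proof}

\subsection{Proof of Theorem \ref{thmmsa}}
\begin{proof}
Let $I$ be dyadic with halves $I'$ and $I''$. We first show that
\begin{equation}\label{pair}
m_{I'}(E)+m_{I''}(E)\le m_I(E)+\Phi_I(E_0).
\end{equation}
The larger term on the left is at most $m_I(E)$. Let $m$ be the smaller one, and suppose $m>0$. Then both $\Sigma_{I'}$ and $\Sigma_{I''}$ contain a point within $e^{-m}<1$ of $E$. These points lie in $[E_0-2,E_0+2]$, and their distance is at most $2e^{-m}$. Thus $m\le\Phi_I(E_0)$, which proves \eqref{pair}.

Let $\mu_l$ be the sum of $m_I(E)$ over the $I\in\D_l$ contained in $J$. By \eqref{pair} and (b), $\mu_{l-1}\le\mu_l+2^{j-l/2}$ for $i<l\le j$. By (c), $\mu_j\le N_j^{1/2}$. Hence $\mu_l\le N_j^{1/2}+3\cdot2^{j-l/2}$ for $i\le l\le j$, and
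\begin{equation}\label{cost}
\sum_{l=i}^j\mu_l\le(j+1)N_j^{1/2}+11\cdot2^{j-i/2}.
\end{equation}

When Lemma \ref{lemres} is applied to $I=I'\cup I''$, we have $Q\le4e^{m_I}$. So \eqref{submult} gives
\[
\log g_I\le\log g_{I'}+\log g_{I''}+C+3m_I .
\]
Iterate this inequality from $J$ down to $\D_i$. Every $I\in\D_i$ satisfies $\log g_I\le m_I$, and by (a) at least $2^{j-i}/3$ of them satisfy $\log g_I\le-2^i$. Using \eqref{cost}, we obtain
\[
\log g_J\le-\tfrac13\,2^j+C2^{j-i/2}+3(j+1)N_j^{1/2}.
\]
The right-hand side is at most $-2^j/4$ once $i\ge i_0(K,c_1)$ and $j\ge j_0(N)$.
\end{proof}

\section{Proof of Theorem \ref{thmbal}}\label{sbal}

\begin{proof}
Write $s=F_1$ and $U_t=e^{-itH}$. Fix a bounded interval $S$, and let $\mathbf E$ denote integration over $(x,s)\in\Omega\times S$.

{\bf Step 1: the asymptotic velocity.}
Call a bounded measurable family of operators $Y(x,s)$ covariant if it satisfies \eqref{stat}. For such families put
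\[
\langle Y,Y'\rangle=\mathbf E\tr(P_0Y^*Y'P_0).
\]
Since $T$ preserves $\PP$, we have $\langle Y^*,Y^*\rangle=\langle Y,Y\rangle$. This remains true for families that are covariant up to scalar phases, such as $U_t$. Hence $Y\mapsto U_t^*YU_t$ is an isometry on covariant families, and it fixes the identity.

The family $v=i[A,X]$ is bounded and covariant, and $\langle1,v\rangle=0$. On the domain of $X$,
\begin{equation}\label{heis}
U_t^*XU_t=X+tv_t,\qquad v_t=\frac1t\int_0^tU_\tau^*vU_\tau\,d\tau .
\end{equation}
By the mean ergodic theorem, $v_t$ converges in the norm just defined. Since $\|v_t\|\le C$, there is a sequence $t\to\infty$ along which $v_t$ converges strongly for almost every $(x,s)$. Its limit $\bar v$ is bounded, self-adjoint and covariant, and $\langle1,\bar v\rangle=0$.

We have $\|XU_tP_0\|_2=t\|v_tP_0\|_2$. For each fixed $s$, the limit in \eqref{subbal} exists by the same ergodic theorem, and its integral over $S$ is $\langle\bar v,\bar v\rangle$. So it suffices to prove $\bar v=0$.

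Suppose that $\bar v\ne0$. As $\langle1,\bar v\rangle=0$, there is $c>0$ such that the covariant projection $\mathcal Q=1_{(-\infty,-c]}(\bar v)$ satisfies
\[
p=\mathbf E\|\mathcal QP_0\|_2^2>0 .
\]
Along our sequence, $X/t+v_t$ converges to $\bar v$ on the domain of $X$, and hence in the strong resolvent sense. So bounded continuous functions of it converge strongly \cite[Theorems VIII.20 and VIII.25]{RS}. Take such a function that vanishes on $(-\infty,-c]$ and equals $1$ on $[-c/2,\infty)$. By \eqref{heis} and dominated convergence,
\begin{equation}\label{escape}
\beta_t:=\mathbf E\|1_{X\ge-ct/2}\,U_t\mathcal QP_0\|_2^2\longrightarrow0 .
\end{equation}

{\bf Step 2: counting small singular values.}
Fix $t$ and $0<\delta<1$. Let $\Pi=1_{X\ge0}$ and $\Lambda=[-2M,2M]^d$. Let $U^\Lambda_t$ be the evolution generated by the restriction of $H$ to $\Lambda$. Denote by $\nu$ the number of singular values smaller than $\delta$ of $\Pi U_t^\Lambda\Pi$, acting on the range of $\Pi1_\Lambda$.

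Apply Theorem \ref{thmdet} with $B$ the restriction of $H-sX$ to $\Lambda$. The field terms commute with $\Pi$, so \eqref{decay} gives $\|\Pi^\perp B\Pi\|_2^2\le CM^{d-1}$. All singular values are at most $1$. Therefore
\[
\mathbf E\,\nu\le CtM^{d-1}/\log(1/\delta).
\]
If $Y$ is a contraction with values in the range of $\Pi1_\Lambda$, the singular value decomposition gives
\[
\|Y\|_2^2\le\nu+\delta^{-2}\|\Pi U^\Lambda_tY\|_2^2 .
\]
We take $Y=\Pi1_\Lambda\mathcal Q1_{\Lambda_0}$ with $\Lambda_0=[0,ct/2]\times[-M,M]^{d-1}$, and expand the Hilbert--Schmidt norms over the sites of $\Lambda_0$.

By covariance, each site can be moved to the first coordinate axis. This replaces $\Lambda$ by a box containing $[-M,M]^d$. Along any sequence of such boxes with $M\to\infty$, the restricted evolutions converge strongly to $U_t$. Dividing by $(2M+1)^{d-1}$ and letting $M\to\infty$, we obtain
\begin{equation}\label{count}
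\sum_{0\le k\le ct/2}\mathbf E\|\Pi\mathcal QP_{ke_1}\|_2^2\le\frac{Ct}{\log(1/\delta)}+\frac1{\delta^2}\sum_{0\le k\le ct/2}\mathbf E\|\Pi U_t\Pi\mathcal QP_{ke_1}\|_2^2 .
\end{equation}

{\bf Step 3: the contradiction.}
By covariance and dominated convergence,
\[
\alpha_k:=\mathbf E\|\Pi^\perp\mathcal QP_{ke_1}\|_2^2=\mathbf E\|1_{X<-k}\mathcal QP_0\|_2^2\longrightarrow0\qquad(k\to\infty).
\]
The $k$th term on the left of \eqref{count} equals $p-\alpha_k$. The $k$th term of the sum on the right is at most $2\alpha_k+2\beta_t$. Divide \eqref{count} by $t$ and let $t\to\infty$ along our sequence. By \eqref{escape},
\[
pc/2\le C/\log(1/\delta).
\]
This is false for small $\delta$.
\end{proof}

\section{The initial scale}\label{sinit}

Let $\Z^2$ act on $\Omega\times\R$ by $\tau^k(x,E)=(T^kx,E-F\cdot k)$. Translation by $k$ identifies $H(x)-E$ on the slab over $I+k_1$ with the corresponding operator on the slab over $I$ at the point $\tau^k(x,E)$. In particular $g_I$, $m_I$ and $\Phi_I$ are invariant under $\tau^{e_2}$. We regard them as functions on the probability space
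\[
\tilde\Omega=(\Omega\times\R)/\tau^{e_2}\simeq\Omega\times[0,1),
\]
whose measure and expectation are denoted by $\tilde\PP$ and $\tilde\E$. The map $f$ induced by $\tau^{e_1}$ is invertible and preserves $\tilde\PP$. Moreover $g_{I+1}=g_I\circ f$.

We use the following weak $L^1$ bound \cite[Lemma 3.1]{AENSS}. If $\mathcal H$ is self-adjoint, $M_1$ and $M_2$ are Hilbert--Schmidt, $\eta\ge0$ and $\lambda>0$, then
\begin{equation}\label{weak}
\Leb\{E:\|M_1(\mathcal H-E-i\eta)^{-1}M_2\|_2>\lambda\}\le C\|M_1\|_2\|M_2\|_2/\lambda ,
\end{equation}
with an absolute constant $C$. For $\eta=0$ the boundary value is meant.

\begin{lemma}\label{lemapriori}
Let $I\subset\Z$ be any interval, let $a,b\in\Z$, and let $\Delta$ be an interval of length at most $3$. Then
\begin{equation}\label{hs}
\|w_a1_\Delta(H_I)\|_2\le C .
\end{equation}
If $I$ is finite, $H_I$ has at most $C|I|$ eigenvalues in $\Delta$. Furthermore,
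\begin{equation}\label{frac}
\int_0^1\|w_aG_I(E+i\eta)w_b\|^{1/2}dE\le C
\end{equation}
for $\eta>0$, and also for $\eta=0$ if $I$ is finite.
\end{lemma}

\begin{proof}
Let $Y=sX_1+X_2$ and $E_0\in\Delta$. Summing first over $n_2$, we get $\|w_a(Y-E_0-i)^{-1}\|_2\le C$. Since $A$ is bounded, the resolvent identity gives the same bound for $w_aG_I(E_0+i)$. This implies \eqref{hs}. The eigenvalue count follows from $R_I\le\sum_{a\in I}w_a^2$.

For \eqref{frac}, take $\Delta=[-1,2]$. The part of $G_I$ with spectrum outside $\Delta$ has norm at most $1$. To the other part we apply \eqref{weak}, with $M_1=w_a1_\Delta(H_I)$ and $M_2=1_\Delta(H_I)w_b$.
\end{proof}

\begin{lemma}\label{lemsmall}
Suppose that \eqref{subbal} holds. For every $\varepsilon>0$ there is $N$ such that $\tilde\PP(g_{[0,N)}>\varepsilon)<\varepsilon$.
\end{lemma}

\begin{proof}
Let $z=E+i\eta$ with $\eta>0$, let $G=(H-z)^{-1}$, and put
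\[
\vartheta(k)=\tilde\E\|R_{\{k\}}GR_{\{0\}}\|_2^2 .
\]
By covariance in the direction $e_2$, the sum over the column $n_1=0$ turns the integral over $E\in[0,1)$ into an integral over $\R$. Plancherel's theorem then gives
\[
\vartheta(k)=2\pi\int_0^\infty e^{-2\eta t}\,\E\|R_{\{k\}}e^{-itH}P_0\|_2^2\,dt .
\]
Thus $\sum_k\vartheta(k)=\pi q/\eta$, and \eqref{subbal} implies $\sum_kk^2\vartheta(k)=o(\eta^{-3})$ as $\eta\to0$. By covariance in the direction $e_1$,
\[
\tilde\E\|w_NGw_0\|_2^2\le C\sum_le^{-\kappa|l|}\vartheta(N+l).
\]
Fix a small $\delta>0$ and let $\eta=\delta/M$. The average of the right-hand side over $M\le N<2M$ is at most
\[
\frac CM\sum_{|k|\ge M/2}\vartheta(k)+Ce^{-\kappa M/4}\frac M\delta ,
\]
which tends to $0$ as $M\to\infty$. So we can choose $N=N(M)\in[M,2M)$ such that $\|w_NGw_0\|\to0$ in probability.

Let $I=[0,N)$ and $G_+=G_{[0,\infty)}(z)$. Cut first at $0$ and then at $N$. The resolvent identity and \eqref{cut} give
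\begin{align*}
\|w_NG_+w_0\|&\le\|w_NGw_0\|\,(1+C\|w_0G_+w_0\|),\\
\|w_NG_I(z)w_0\|&\le(1+C\|w_NG_I(z)w_N\|)\,\|w_NG_+w_0\|.
\end{align*}
By \eqref{frac}, the factors in parentheses are bounded in probability. Hence $\|w_NG_I(z)w_0\|\to0$ in probability.

It remains to remove $\eta$. Let $E_k$ be the eigenvalues of $H_I$ in $[-1,2]$, with orthonormal eigenvectors $\psi_k$, and put $b_k=\|w_N\psi_k\|\|w_0\psi_k\|$. By Lemma \ref{lemapriori}, there are at most $CM$ of them, and $\sum b_k\le C$. For $E\in[0,1)$,
\[
\|w_N(G_I(z)-G_I(E))w_0\|\le\eta+\sum_k\frac{\eta\,b_k}{|E-E_k|^2}.
\]
Remove the $\sqrt\delta/M$-neighborhoods of the $E_k$, which have total measure at most $C\sqrt\delta$. The integral of the right-hand side over the remaining $E$ is at most $C\sqrt\delta$. So the difference exceeds $\delta^{1/4}$ with probability at most $C\delta^{1/4}$. To finish, take $\delta$ small and then $M$ large.
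\end{proof}

\begin{lemma}\label{lemexp}
Suppose that \eqref{subbal} holds. For every $\varepsilon>0$ there is $N$ such that
\[
\tilde\PP\big(g_{[0,2^iN)}<e^{-2^i}\big)\ge1-\varepsilon\qquad\text{for all }i\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\delta>0$ be small, and use Lemma \ref{lemsmall} to choose $N$ with $\tilde\PP(g_{[0,N)}>\delta)<\delta$. Divide $[0,2^iN)$ into $2^i$ intervals of length $N$. By Markov's inequality, with probability at least $1-2\delta$, at least half of them satisfy $g_I\le\delta$. On this event, repeated use of \eqref{submult} gives
\[
\log g_{[0,2^iN)}\le-2^{i-1}\log(1/\delta)+\xi .
\]
Here $\xi\ge0$ is a sum of $2^i$ terms $\log_+g_I$ and of $2^i-1$ terms $\log_+(CQ^3)$.

By \eqref{frac}, $\tilde\E\xi\le C2^i$, and this constant does not depend on $N$. So $\xi\le2C2^i/\varepsilon$ with probability at least $1-\varepsilon/2$. It suffices to take $\delta\le\varepsilon/4$ with $\frac12\log(1/\delta)>1+2C/\varepsilon$.
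\end{proof}

\section{Resonances and ergodic averages}\label{sres}

\subsection{Resonances between disjoint slabs}

\begin{lemma}\label{lemweg}
Let $S$ and $\Delta$ be bounded intervals, let $L\ge1$, and let $I,I'\subset[-L,L]$ be disjoint intervals. For every $x$ and $\delta>0$,
\[
\Leb\{s\in S:\dist(\Delta\cap\spec H_I,\ \Delta\cap\spec H_{I'})\le\delta\}\le CL^4\delta ,
\]
where $C$ may also depend on $S$ and $\Delta$.
\end{lemma}

\begin{proof}
The operator $H_I$ has compact resolvent and depends on $s$ through the bounded term $sXR_I$. Its eigenvalues can therefore be labeled as real analytic functions of $s\in\R$ \cite[Theorem VII.3.9]{Kato}. Their derivatives are expectation values of $X$, and so lie in $[\min I,\max I]$.

Fix $s_0\in S$. A branch that visits $\Delta$ for some $s\in S$ is within $CL$ of $\Delta$ at $s_0$. By Lemma \ref{lemapriori}, there are at most $CL^2$ such branches. The same holds for $I'$. The difference of a branch of $H_I$ and a branch of $H_{I'}$ has derivative of constant sign and of modulus at least $1$. So it lies in $[-\delta,\delta]$ on a set of measure at most $2\delta$.
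\end{proof}

\subsection{Invariant functions}
The next lemma is a version of the argument of Pugh and Shub \cite{PS}.

\begin{lemma}\label{leminv}
For all $s$ outside a countable set, the following holds for every $L\ge1$. If $\varphi\in L^2(\tilde\Omega)$ is invariant under $f^L$, then its lift to $\Omega\times\R$ is almost everywhere equal to a function of $x$ alone.
\end{lemma}

\begin{proof}
Fix $L$. Let $\sigma$ be a finite measure on $\R^2/\Z^2$ of maximal spectral type for the action of $T^{Le_1}$ and $T^{e_2}$ on $L^2(\Omega)$. Put
\[
\ell_s=\{(Ls\xi,\xi)\bmod\Z^2:\xi\in\R\setminus\{0\}\}.
\]
Two different sets $\ell_s$ have countable intersection, so only countably many are charged by the continuous part of $\sigma$. Each atom of $\sigma$ lies in only countably many $\ell_s$. Hence $\sigma(\ell_s)=0$ for all but countably many $s$. Fix such an $s$.

The translations $V_u\varphi(x,E)=\varphi(x,E+u)$ form a strongly continuous unitary group on the space of $f^L$-invariant functions. Let $\mathcal M$ be the orthogonal complement, in this space, of the fixed vectors of the group. We must show that $\mathcal M=\{0\}$.

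For $0<r\le1$, define a bounded map $\Theta_r:\mathcal M\to L^2(\Omega)$ by $\Theta_r\varphi(x)=\int_0^r\varphi(x,E)\,dE$. Invariance of $\varphi$ gives
\[
(\Theta_r\varphi)\circ T^k=\Theta_rV_{F\cdot k}\varphi,\qquad k\in L\Z\times\Z .
\]
The representation $k\mapsto V_{F\cdot k}$ on $\mathcal M$ has spectral measure carried by $\ell_s$. A bounded intertwining operator also intertwines the spectral measures. Since $\sigma(\ell_s)=0$, it follows that $\Theta_r=0$ for every $r$. Thus $\mathcal M=\{0\}$.
\end{proof}

\subsection{Decay at all non-resonant energies}

\begin{theorem}\label{thmall}
For almost every $s$ and almost every $x$, there is $N$ with the following property. Let $\Delta$ be a bounded interval and let $j$ be large, depending on $s$, $x$ and $\Delta$. If $J\in\D_j$, $J\subset[-7N_j,7N_j)$, $E\in\Delta$ and $m_J(E)\le N_j^{1/2}$, then $g_J(E)\le e^{-2^j/4}$.
\end{theorem}

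\begin{proof}
Let $S$ be a bounded interval. By Lemma \ref{lemweg}, for every $x$, $E_0\in[0,1)$ and $l\ge1$,
\[
\Leb\{s\in S:\Phi_{[0,N_l)}(E_0)>\lambda\}\le CN_l^6e^{-\lambda}.
\]
So $\int_S\tilde\E\Phi_{[0,N_l)}\,ds\le C\log N_l$. Consequently, for almost every $s$,
\begin{equation}\label{sumphi}
\sum_{l\ge1}2^{-l/2}\,\tilde\E\Phi_{[0,N_l)}<\infty\qquad\text{for every }N .
\end{equation}
Fix $s$ for which \eqref{subbal}, \eqref{sumphi} and Lemma \ref{leminv} hold. Fix $\varepsilon>0$, and take $N$ from Lemma \ref{lemexp}. It suffices to show that this $N$ works with probability at least $1-4\varepsilon$.

{\bf Condition (b).}
Put
\[
\Phi_l^*=\sup_{r\ge1}\frac1{2r}\sum_{-r\le k<r}\Phi_{[0,N_l)}\circ f^{kN_l}.
\]
The maximal ergodic inequality gives $\tilde\PP(\Phi_l^*>\lambda)\le2\tilde\E\Phi_{[0,N_l)}/\lambda$. By \eqref{sumphi} and the Borel--Cantelli lemma, for almost every $(x,E_0)\in\Omega\times\R$ there is $l_0$ such that $\Phi^*_l\le2^{l/2}/14$ for all $l\ge l_0$. Then (b) holds whenever $j\ge i\ge l_0$ and $J\subset[-7N_j,7N_j)$.

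{\bf Condition (a).}
The function $g_I$ is continuous in $E$ off the spectrum. So by Lemma \ref{lemexp} there is $\delta_i>0$ such that the set
\[
\mathcal G_i=\{(x,E):g_{[0,N_i)}(x,E')\le e^{-2^i}\text{ whenever }|E'-E|\le\delta_i\}
\]
has probability at least $1-2\varepsilon$. The forward and backward Birkhoff averages of $1_{\mathcal G_i}$ under $f^{N_i}$ converge almost everywhere to the same limit. By Lemma \ref{leminv}, this limit is a function $\chi_i(x)$ of $x$ alone. Since $\E\chi_i\ge1-2\varepsilon$, we have $\PP(\chi_i\ge1/2)\ge1-4\varepsilon$. Hence, with probability at least $1-4\varepsilon$,
\begin{equation}\label{often}
\chi_i(x)\ge1/2\quad\text{for infinitely many }i .
\end{equation}

{\bf Conclusion.}
Fix $x$ that satisfies \eqref{often}, and for which the preceding almost everywhere statements hold at almost every energy. Cover $\Delta$ by finitely many intervals $[E_0-1,E_0+1]$ such that each $l_0(x,E_0)$ is finite. Choose $i$ as in \eqref{often}, larger than $i_0$ and than all these $l_0$.

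Next cover $\Delta$ by finitely many intervals of radius $\delta_i$, centered at energies where the Birkhoff averages converge to $\chi_i(x)$. There are fourteen intervals $J\in\D_j$ in $[-7N_j,7N_j)$. The average over each of them is a fixed linear combination of Birkhoff averages, and it tends to $\chi_i(x)$ as $j\to\infty$. So for large $j$, condition (a) holds for all these $J$ and all $E\in\Delta$. Condition (c) is our hypothesis, and Theorem \ref{thmmsa} applies.
\end{proof}

\section{Proof of Theorem \ref{thmloc}}\label{sloc}

\begin{proof}
After dividing $H$ by $F_2$, we may assume that $F=(s,1)$. It suffices to consider $\Delta=[-r,r]$ with $r$ a positive integer.

{\bf Step 1: no double resonances.}
Say that $E$ is $L$-resonant for a set $\Lambda\subset\Z$ if $\dist(E,\spec H_I)<e^{-\sqrt L}$ for some interval $I\subset\Lambda$. Consider the set of $s$ in a bounded interval for which some $E\in\Delta$ is $L$-resonant both for $[-L,L)$ and for $[-7L,-2L)\cup[2L,7L)$. By Lemma \ref{lemweg}, its measure is at most $CL^8e^{-\sqrt L}$. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $(s,x)$ this happens for only finitely many $L$. Fix such a pair that also satisfies Theorem \ref{thmall}.

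{\bf Step 2: an alternative.}
Let $L=N_j$ with $j$ large, and put $\Lambda_L=[-6L,-3L)\cup[3L,6L)$. Suppose that $E\in\Delta$, $H\psi=E\psi$ and $(1+|X|)^{-1}\psi\in\ell^2$. Write $\rho_L(\psi)=\sum_{|k|\le7}\|w_{kL}\psi\|$. We claim that
\begin{equation}\label{alt}
\min\{\|w_0\psi\|,\ \|R_{\Lambda_L}\psi\|\}\le e^{-2^j/5}\rho_L(\psi).
\end{equation}

If $E$ is not $L$-resonant for $[-L,L)$, apply \eqref{mid} with $(a,b,c)=(-L,0,L)$. Here $Q\le4e^{\sqrt L}$, and Theorem \ref{thmall} bounds both transmissions by $e^{-2^j/4}$. This gives the bound on $\|w_0\psi\|$.

Otherwise, by Step 1, $E$ is not $L$-resonant for $[-7L,-2L)\cup[2L,7L)$. The same argument, applied to $(b-L,b,b+L)$ with $b=\pm3L,\pm6L$, gives
\[
\|w_b\psi\|\le Ce^{2\sqrt L-2^j/4}\rho_L(\psi).
\]
Now apply \eqref{bulk} to the two components of $\Lambda_L$. This costs a further factor $Ce^{\sqrt L}$, and \eqref{alt} follows.

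{\bf Step 3: eigenfunctions.}
By \eqref{hs}, $(1+|X|)^{-1}1_\Delta(H)$ is Hilbert--Schmidt. By the generalized eigenfunction expansion (see \cite{KKS}), for spectrally almost every $E\in\Delta$ there is a solution $\psi\ne0$ as in Step 2.

Take any such solution. Then $\rho_L(\psi)=O(L)$, while $\|w_0\psi\|>0$ does not depend on $j$. So for large $j$, \eqref{alt} is a bound on $\|R_{\Lambda_L}\psi\|$. The sets $\Lambda_{N_j}$ cover all large $|n_1|$. Hence $e^{\gamma|X|}\psi\in\ell^2$ for some $\gamma>0$, and $E$ is an eigenvalue. Since there are only countably many eigenvalues, the spectrum is pure point.

To obtain decay across the strip, let $Y=sX_1+X_2$ and $\zeta=\min\{\gamma'|Y|,M\}$. For small $\gamma'>0$, \eqref{decay} gives $\|e^\zeta Ae^{-\zeta}\|\le C$ uniformly in $M$. The eigenvalue equation then gives
\[
\|(Y-E)e^\zeta\psi\|\le C\|e^\zeta\psi\|.
\]
So the part of $e^\zeta\psi$ where $|Y-E|\ge2C$ has norm at most $\frac12\|e^\zeta\psi\|$. The other part is bounded uniformly in $M$. Letting $M\to\infty$, we get $e^{\gamma'|Y|}\psi\in\ell^2$. As $|n|\le(1+|s|)(|n_1|+|F\cdot n|)$, the function $\psi$ decays exponentially. This proves (1).

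{\bf Step 4: dynamics.}
Let $\psi_k$ be an orthonormal basis of eigenfunctions for the range of $1_\Delta(H)$. By \eqref{alt}, the Cauchy--Schwarz inequality and \eqref{hs},
\begin{align*}
\sup_t\|R_{\Lambda_L}e^{-itH}1_\Delta(H)w_0\|&\le\sum_k\|R_{\Lambda_L}\psi_k\|\|w_0\psi_k\|\\
&\le e^{-2^j/5}\sum_k\rho_L(\psi_k)\big(\|w_0\psi_k\|+\|R_{\Lambda_L}\psi_k\|\big)\\
&\le C(\Delta)L^{1/2}e^{-2^j/5}.
\end{align*}
A finitely supported $\phi$ lies in the range of $w_0$, so all moments of $X$ stay bounded in time.

The iterated commutators of $A$ with $Y$ are bounded. Hence $H^p$ and $Y^p$ have the same domain for every positive integer $p$, and $Y^p1_\Delta(H)$ is a bounded operator. So the moments of $Y$ stay bounded as well. This proves (2).
\end{proof}

\section{Proof of the results in Section \ref{sapp}}\label{sproofapp}

\begin{proof}[\bf Proof of Corollary \ref{corharper}]
Replace $\alpha n_1$ by $x+\alpha n_1$, where $x\in\R/\Z$. The resulting family is stationary for $T^kx=x+k_1\alpha$. Its members are conjugate to one another by the diagonal unitaries $e^{2\pi ixn_2}$. So the almost sure statement of Theorem \ref{thmloc} holds for $x=0$.
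\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmfloq}]
In the Fourier basis, the operator $\mathcal K=-i\omega\cdot\partial_\theta+h(\theta)$ on $L^2(\T^2;\C^q)$ has the form $A+\omega\cdot n$. Here $A$ is translation invariant and satisfies \eqref{decay}. By Theorem \ref{thmloc}, for almost every $\omega_1$ the operator $\mathcal K$ has pure point spectrum, and its eigenfunctions are real analytic. We may assume that $\omega_1/\omega_2$ is irrational. Then every eigenfunction $\phi$ has constant length, because $\omega\cdot\partial_\theta|\phi|^2=0$.

Let $\phi_1,\dots,\phi_r$ be a maximal family of eigenfunctions that are orthonormal at every $\theta$. The functions $e^{ik\cdot\theta}\phi_l$ are also eigenfunctions, so their closed span reduces $\mathcal K$. Its orthogonal complement consists of the functions that are pointwise orthogonal to all $\phi_l$. If $r<q$, this complement is non-zero and contains an eigenfunction, which contradicts maximality. Thus $r=q$.

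Let $Z$ have columns $\phi_l$, and let $\mu$ be the diagonal matrix of their eigenvalues. Then $Z(\theta+\omega t)e^{-it\mu}Z(\theta)^{-1}$ solves the initial value problem that defines $\mathcal U$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{corpump}]
Define $\mathcal K$ as above, now on $\T^d$. We have
\[
(e^{-it\mathcal K}\phi)(\theta+\omega t)=\mathcal U(t,\theta)\phi(\theta),\qquad i[\mathcal K,X_1]=-\partial_1h .
\]
So the operator $v_t$ in \eqref{heis} is multiplication by minus the matrix in the statement. The normalized $L^2$ norm of that matrix is $\|v_tP_0\|_2=t^{-1}\|X_1e^{-it\mathcal K}P_0\|_2$. It tends to $0$ by Theorem \ref{thmbal}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{corchain}]
In the Fourier basis, $\mathcal K=-i\omega\partial_\theta+B(x,\theta)+FX$ has the form $A(x)+FX_1+\omega X_2$, where $A$ is stationary on $\Z^2$ with $T^{e_2}$ the identity. So Theorem \ref{thmloc} applies. The operator $e^{-2\pi i\mathcal K/\omega}$ is unitarily equivalent to the tensor product of the identity with the one-period propagator \cite{How}. Hence the propagator has pure point spectrum. Each of its eigenvectors is the value at $\theta=0$ of an eigenfunction of $\mathcal K$, and therefore decays exponentially.
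\end{proof}

\appendix
\section{A determinant estimate at complex fields}

\begin{proof}[\bf Proof of Theorem \ref{thmdet}]
Let $e_1,\dots,e_r$ be an orthonormal basis of the range of $\Pi$ that consists of eigenvectors of $X$. Put $e=e_1\wedge\dots\wedge e_r$. Let $B$ and $X$ act as derivations on the $r$th exterior power. Denote by $\hat B$ and $\hat X$ the resulting Hermitian operators, shifted by constants so that $\langle e,\hat Be\rangle=\langle e,\hat Xe\rangle=0$.

Then $\hat Xe=0$. Replacing a non-negative eigenvalue of $X$ by a negative one lowers the sum of the eigenvalues by at least $1$, so $\hat X\le-1$ on $e^\perp$. The vector $b=\hat Be$ lies in $e^\perp$, and $\|b\|=\|\Pi^\perp B\Pi\|_2$.

Consider the entire function
\[
\varphi(z)=\langle e,e^{-it(\hat B+z\hat X)}e\rangle .
\]
For real $s$, $|\varphi(s)|=|\det(\Pi e^{-it(B+sX)}\Pi)|$. For $\operatorname{Im}z\ge0$, the real part of $-i(\hat B+z\hat X)$ is $(\operatorname{Im}z)\hat X\le0$, so $|\varphi(z)|\le1$.

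We now bound $|\varphi(i\eta)|$ from below for large $\eta$. Write
\[
e^{-i\tau(\hat B+i\eta\hat X)}e=\alpha(\tau)e+y(\tau),\qquad y(\tau)\perp e .
\]
If $\hat B_\perp$ denotes the compression of $\hat B$ to $e^\perp$, then
\[
\alpha'=-i\langle b,y\rangle,\qquad y'=(-i\hat B_\perp+\eta\hat X)y-i\alpha b .
\]
The semigroup generated by $-i\hat B_\perp+\eta\hat X$ on $e^\perp$ has norm at most $e^{-\eta\tau}$. Since $|\alpha|\le1$ and $y(0)=0$, we get $\|y\|\le\|b\|/\eta$. Hence
\[
|\varphi(i\eta)|=|\alpha(t)|\ge1-t\|b\|^2/\eta .
\]
Poisson's inequality for the subharmonic function $\log|\varphi|\le0$ gives, for $\eta>t\|b\|^2$,
\[
\int_\R\frac{\eta^2}{s^2+\eta^2}\big(-\log|\varphi(s)|\big)\,ds\le-\pi\eta\log\Big(1-\frac{t\|b\|^2}{\eta}\Big).
\]
Let $\eta\to\infty$ and use monotone convergence.
\end{proof}

\end{document}
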